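\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\cK}{\mathcal K}
\newcommand{\bE}{\mathbf E}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\can}{\mathrm{can}}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\pol}{\mathrm{pol}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Sel}{\mathrm{Sel}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\End}{End}

\begin{document}
\title[$p$-adic Kronecker limit formulas in all weights]{$p$-adic Kronecker limit formulas in all weights for arbitrary elliptic curves}
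\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be an elliptic curve over a $p$-adic field, with no condition on $p$, on the reduction or on the endomorphisms. We construct its $p$-adic Eisenstein-Kronecker functions and prove a Kronecker limit formula in every weight, relating them to a limit of theta values at division points. Weight two contains the formula of Bannai, Furusho and Kobayashi for CM curves. A global form of the formula gives equations in these functions for integral points. We show that for every elliptic curve over $\Q$ these equations have only finitely many $p$-integral solutions.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}

\section{Introduction}

Let $\Gamma\subset\C$ be a lattice of covolume $\pi A$, and put $\chi_z(\gamma)=\exp((\gamma\bar z-z\bar\gamma)/A)$. The Eisenstein-Kronecker functions of $\Gamma$ are the series $\sum_{\gamma\ne0}\chi_z(\gamma)\bar\gamma^{-m}\gamma^{-n}$, summed by analytic continuation where necessary. We call $m+n$ the weight. Kronecker's second limit formula evaluates the function with $m=n=1$ in terms of the reduced theta function and the discriminant:
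$$
A\sum_{\gamma\neq0}\frac{\chi_z(\gamma)}{|\gamma|^2}=-\log|\theta(z)|^2+\frac{|z|^2}{A}-\frac1{12}\log|\Delta|^2 .
$$
Bannai, Furusho and Kobayashi \cite{BFK} defined $p$-adic counterparts $E^{\mathrm{col}}_{m,n}$ of these series by Coleman integration, and proved that $E^{\mathrm{col}}_{1,1}=-\log_p\theta-\frac1{12}\log_p\Delta$. They assume that $p\geq5$, and that the curve is defined over an imaginary quadratic field, has complex multiplication by its ring of integers, and has good reduction above $p$. Our aim is to remove all of these hypotheses and to extend the formula from weight two to every weight.

Fix a prime $p$ and a branch $\log_p$ of the logarithm. Let $E:y^2=4x^3-g_2x-g_3$ be an elliptic curve over a finite extension $L\subset\C_p$ of $\Q_p$, and put $U=E\setminus\{0\}$ and $\Delta=g_2^3-27g_3^2$. Fix any $s_2\in L$, and let $\omega=dx/y$ and $\eta=(x+s_2)\omega$. In \S\ref{sec:constr} we define functions $E_{m,n}$ and $\log_p\theta$ on $U(\overline L)$. In the situation of \cite{BFK}, with $s_2$ equal to their $e^*_{0,2}$, they are the functions of that paper.

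Let $V$ be the rational $p$-adic Tate module of $E$. Its de Rham realization $V_\dR$ is dual to $H^1_\dR(E)\otimes\C_p$, and we let $X,Y$ be the basis dual to $\omega,\eta$. For $k\geq2$ we put
$$
\bE_k(z):=\sum_{\substack{m+n=k\\ m,n\geq1}}E_{m,n}(z)X^{m-1}Y^{n-1}\in\Sym^{k-2}V_\dR .
$$
For $z\in E(L)$, let $0\to V\to K_z\to\Q_p\to0$ be the Kummer extension. A point $z'$ with $p^rz'=z$ defines a lift $[z']$ of $1$ to the natural lattice of $K_z$ modulo $p^r$. Let $c>1$ be prime to $6p$. Let ${}_c\theta$ be the function with divisor $c^2(0)-E[c]$ which is invariant under the norm along $[N]$ for all $N$ prime to $c$ (\cite{Ka2} Proposition 1.3). For $cz\ne0$ we put
\begin{equation}\label{eq:Theta}
\Theta_k(z):=\frac1{(k-2)!}\varprojlim_r\sum_{p^rz'=z}{}_c\theta(z')\otimes[z']^{k-2}\in H^1\bigl(L,\Sym^{k-2}K_z(1)\bigr).
\end{equation}
Here ${}_c\theta(z')$ stands for its Kummer class modulo $p^r$, and the sum is a corestriction. We write $\Log$ for the Bloch-Kato logarithm, extended to all classes as in \S\ref{ss:review}. Finally, $\tau_z\in\Fil^0K_{z,\dR}$ denotes the lift of $1$ which differs from the canonical lift of \S\ref{ss:review} by a multiple of $X$.

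\begin{theorem}[$p$-adic Kronecker limit formulas]\label{thm:main}
For every prime $p$ and every elliptic curve $E/L$ we have the following.
\begin{enumerate}
\item For $z\neq0$,
$$E_{1,1}(z)=-\log_p\theta(z)-\frac1{12}\log_p\Delta .$$
\item For $k\geq2$ and every $z\in E(L)$ with $cz\neq0$,
$$
\Log\Theta_k(z)=\sum_{j=2}^k\bigl(c^{2-j}\bE_j(cz)-c^2\bE_j(z)\bigr)\frac{\tau_z^{k-j}}{(k-j)!}.
$$
\end{enumerate}
\end{theorem}

Part (1) contains \cite{BFK} Theorem 1.2, whose ancestor at ordinary primes is due to Katz \cite{Kz}. It is close to known descriptions of $p$-adic local heights \cite{BB}, and the main new content is part (2) for $k\geq3$. For torsion $z$ the classes \eqref{eq:Theta} are the elliptic Soul\'e elements of Kings \cite{Ki}, who related them to the polylogarithm of Beilinson and Levin \cite{BL}. The syntomic realization of the polylogarithm was computed in \cite{BKT} for CM curves with good reduction, and in \cite{BKi}, \cite{Sp} on the ordinary locus. For good reduction and low weight, see Coleman and de Shalit \cite{CdS} and the recent work of Balakrishnan, Bianchi and Dogra \cite{BBD}. The counterpart of (2) for the multiplicative group is the Coleman-Ihara formula (see \cite{NaSW}).

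The formula has a global form without the auxiliary integer $c$. Suppose that $E$ is defined over a number field $F\subset L$. Let $T$ be a finite set of primes of $F$ containing those above $p$ and those of bad reduction, and let $G_T$ be the Galois group of the maximal extension unramified outside $T$ and infinity. Let $\Sigma_T\subset E(F)$ be the set of points which reduce to $0$ at no prime outside $T$, and put $\Lambda=E(F)\otimes\Q_p$.

\begin{theorem}[Global limit formula]\label{thm:global}
There are canonical finite-dimensional $\Q_p$-vector spaces $\Phi_k$ for $k\geq1$ and elements $\{z\}_k\in\Phi_k$ for $z\in\Sigma_T$, with $\Phi_1=\Lambda$ and $\{z\}_1=z$, having the following properties for $k\geq2$.
\begin{enumerate}
\item There is an exact sequence
$$0\to H^1\bigl(G_T,\Sym^{k-2}V(1)\bigr)\to\Phi_k\xrightarrow{\ d\ }\Phi_{k-1}\otimes\Lambda,$$
and $d\{z\}_k=\{z\}_{k-1}\otimes z$.
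\item The map $\Log$ on $\ker d$ extends to a linear map $\rho_k:\Phi_k\to\Sym^{k-2}V_\dR$ such that $\rho_k\{z\}_k=\bE_k(z)$.
\end{enumerate}
\end{theorem}

Thus $\sum a_i\bE_k(z_i)$ is the logarithm of a global class whenever $\sum a_i\{z_i\}_{k-1}\otimes z_i=0$. This is the role which \cite{BFK} anticipated for these functions in the elliptic Zagier conjecture. Part (1) is a version of the $\ell$-adic formalism of Wildeshaus \cite{W}, and we use a linearization which also appears in \cite{BBD}.

Now let $F=\Q$. Let $\Sel_N\subset\prod_{k\leq N}\Phi_k$ be the affine variety with equations $d\xi_k=\xi_{k-1}\otimes\xi_1$ for $2\le k\le N$. Let $Z_N$ be the set of $z\in U(\Q_p)$ such that $(\bE_k(z))_{2\leq k\leq N}$ lies in the Zariski closure of the image of $\Sel_N(\C_p)$ under $(\rho_k)$. It contains $\Sigma_T$ by Theorem \ref{thm:global}.

\begin{theorem}\label{thm:finite}
Let $E$ be any elliptic curve over $\Q$ and $p$ any prime. Then $\dim\Sel_N\leq N^2/4+O(N)$, and for large $N$ the set $Z_N$ has finite intersection with every compact subset of $U(\Q_p)$. If $p$ is odd and of good reduction, then the Chabauty-Kim set $U(\Z_p)_{S,N}$ is also finite for large $N$, for every finite set $S$ of primes different from $p$.
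\end{theorem}

In weight two, equations of this kind are known to cut out a finite set when the rank is at most one \cite{Km3}, \cite{BB}. Kim \cite{Km2} proved finiteness in large depth for CM curves. In \cite{BBD}, weight three is used for rank at most two, assuming that a $p$-adic $L$-value does not vanish. Theorem \ref{thm:finite} has no hypothesis on the rank, on the endomorphisms or on $L$-values. It implies Siegel's theorem for $E$, which is not used in the proof.

We do not prove that the symbols $\{z\}_k$ account for all of $\ker d$, nor that the sets in Theorem \ref{thm:finite} eventually consist of global points.

\tableofcontents

\section{Construction of the $p$-adic Eisenstein-Kronecker functions}\label{sec:constr}

This section recalls an integration theory valid for every reduction type. We then define $E_{m,n}$ by the normalization introduced in \cite{BFK}, and prove that these functions are algebraically independent. We enlarge $L$ whenever convenient; none of the constructions is affected by this.

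\subsection{Review of canonical paths}\label{ss:review}

For a de Rham representation $W$ of the Galois group of $L$, put $W_\dR=D_\dR(W)\otimes_L\C_p$. We identify $W(1)_\dR$ with $W_\dR$ as usual, shifting the Hodge filtration. We call $W$ \emph{mixed} if it is given a finite increasing filtration whose $i$-th graded piece has a Weil-Deligne representation which is pure of weight $i$, in the sense of the weight-monodromy conjecture. Morphisms are required to respect this filtration. For any reduction type, $V$ is pure of weight $-1$. We use the following results.

(A) The weight filtration of a mixed Weil-Deligne representation has a canonical linear splitting, functorial and compatible with tensor products (\cite{BeL} Lemma 2.12 and Definition 2.13, extending \cite{V}). The branch $\log_p$ transports it from $D_{\mathrm{pst}}(W)$ to $W_\dR$. So each element of the weight zero graded piece has a \emph{canonical lift} to $W_\dR$.

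(B) Let $C/L$ be a smooth geometrically connected curve and $b,z\in C(L)$. Let $\Pi(b,z)$ be the dual of the affine ring of the torsor of $\Q_p$-pro-unipotent \'etale paths. It is pro-mixed \cite{BeL}, with weight zero quotient $\Q_p$. The pro-local system $\Pi(b,-)$ is de Rham and is associated with the universal unipotent connection $\Pi^\dR(b,-)$. The resulting isomorphisms on fibres respect composition, coproducts and Hodge filtrations (\cite{Bet} Theorem 1.4). They are induced by the $p$-adic Riemann-Hilbert functor, and so are functorial in $C$.

(C) Suppose that the connection of a de Rham local system on a closed disc has a horizontal basis. Then parallel transport between two $L$-points comes from an isomorphism of the modules $D_{\mathrm{pst}}$ of the fibres (\cite{Sh}; see \cite{BeS} \S3).

(D) For $W$ de Rham there is a functorial isomorphism $H^1(L,W\otimes B^+_\dR)\cong\Fil^0D_\dR(W)$ (\cite{Ka1} II \S1.2). An extension of $\Q_p$ by $W$ whose class vanishes in this group is de Rham.

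Let $W$ be mixed with negative weights and $\Fil^0W_\dR=0$. By (D), any extension $P$ of $\Q_p$ by $W$ is mixed. The element $1$ has a unique lift $u_{\Fil}\in\Fil^0P_\dR$ and a canonical lift $u_\can$. We define
$$\Log[P]:=u_{\Fil}-u_\can\in W_\dR .$$
This extends the inverse of the Bloch-Kato exponential, and it sends the Kummer class of $a\in L^\times$ to $\log_pa$.

The canonical path $\gamma_{b,z}\in\Pi(b,z)_\dR$ is the canonical lift of $1$. By (A) and (B) it is group-like, and compatible with composition and with morphisms of curves. By (C) it acts on a unipotent connection by the usual parallel transport when $z$ is close to $b$.

A \emph{Coleman function} on $C$ is a function $z\mapsto\phi(\gamma_{b,z}v)$ on $C(\overline L)$, where $\cW$ is a unipotent connection, $v\in\cW_b$, and $\phi:\cW\to\cO_C$ is an algebraic linear form, all with coefficients in $\C_p$. These functions are locally analytic on $C(L')$ for each finite $L'/L$, and they form a ring stable under pull-back. If such a function vanishes near one point, then $v$ lies in the largest subconnection of $\ker\phi$, so the function vanishes everywhere. For a regular $1$-form $\alpha$, the connection $(g,w)\mapsto(dg-\phi(w)\alpha,\nabla w)$ on $\cO_C\oplus\cW$ provides a primitive of $\phi(\gamma_{b,z}v)\alpha$. Hence primitives exist and are unique up to a constant. For a unit $f$, the function $\log_pf$ is a primitive of $df/f$.

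This is Vologodsky's prescription, applied to the \'etale path spaces. We do not need to compare it with his log-crystalline construction. The comparison with Coleman's original theory is Proposition \ref{prop:col}.

\subsection{The functions $E_{m,n}$}\label{ss:E}

Let $\partial$ be the derivation dual to $\omega$, and let $\lambda$ be the abelian logarithm, which is the odd Coleman primitive of $\omega$. Let $\sigma$ and $\zeta$ be the Weierstrass functions, and let $\psi_N=\sigma(Nz)/\sigma(z)^{N^2}\in\cO(U)$ be the division polynomial. As in \cite{BKT}, put
$$\Xi(z,w):=e^{-\zeta(z)w}\frac{\sigma(z+w)}{\sigma(z)\sigma(w)}.$$
Expanding $\log\sigma(z+w)$ in $w$ shows that the coefficients of this Laurent series in $w$ are universal polynomials in $g_2,g_3,x,y$.

Let $F_1$ be the odd Coleman primitive of $-\eta$ on $U$, and define $F_n$ by
$$\sum_{n\geq0}F_n(z)w^{n-1}:=e^{F_1(z)w}\,\Xi(z,w).$$
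We have
\begin{equation}\label{eq:F1}
NF_1(Nz)-N^2F_1(z)=(\partial\psi_N/\psi_N)(z),
\end{equation}
because both sides are odd and have the same derivative.

\begin{proposition}[Distribution relation]\label{prop:E}
There is a unique family of Coleman functions $E_{m,n}$ on $U$, for $m,n\geq0$, such that $E_{0,n}=(-1)^{n-1}F_n$, $\partial E_{m+1,n}=-E_{m,n}$, and
\begin{equation}\label{eq:dist}
\sum_{Nz'=z}E_{m,n}(z')=N^{2-m-n}E_{m,n}(z)\qquad(N\geq1).
\end{equation}
\end{proposition}

\begin{proof}
The distribution relation of the complex Kronecker theta function (\cite{BKo} Proposition 1.16) may be written as
$$\sum_{Nz'=z}\exp\Bigl(-\frac{w}{N^2}\frac{\partial\psi_N}{\psi_N}(z')\Bigr)\Xi(z',w)=N\,\Xi(z,w/N).$$
This is an algebraic identity, so it holds over any field of characteristic zero. Multiplying by $e^{F_1(z)w/N}$ and using \eqref{eq:F1} gives \eqref{eq:dist} for $m=0$.

Let $m\geq1$ and $k=m+n$, and let $f$ be a primitive of $-E_{m-1,n}\omega$. The operators $T_Nf(z)=N^{k-2}\sum_{Nz'=z}f(z')$ commute, and they multiply constants by $N^k$. The pull-back of $T_Nf-f$ by $[N]$ is a Coleman function, and its derivative vanishes by induction. So $T_Nf-f$ is constant. Exactly one choice of $f$ satisfies $T_2f=f$. For this choice the constant $T_Nf-f$ is fixed by $T_2$, hence is zero.
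\end{proof}

For example, $E_{m,0}=-(-\lambda)^m/m!$. The following observation allows us to identify functions near the origin.

\begin{lemma}\label{lem:const}
Let $E_1\subset E(L)$ be an open pro-$p$ subgroup and $a\neq0$ an integer. A locally constant function $\delta$ on $E_1\setminus\{0\}$ with $\delta(Nz)=N^a\delta(z)$ for all positive $N\equiv1\bmod p$ is zero.
\end{lemma}

\begin{proof}
For $N=1+p^r$ with $r$ large, we have $\delta(Nz)=\delta(z)$ and $N^a\neq1$.
\end{proof}

Let $\theta(w)$ be the power series $e^{-s_2w^2/2}\sigma(w)$.

\begin{proposition}\label{prop:theta}
There is a unique function $\log_p\theta$ on $U(\overline L)$ which, for each finite $L'/L$, is continuous on $U(L')$ and equals $\log_p(\theta(\lambda(z)))$ near $0$, and which satisfies
\begin{equation}\label{eq:logtheta}
\log_p\theta(Nz)=N^2\log_p\theta(z)+\log_p\psi_N(z)\qquad(Nz\neq0).
\end{equation}
It is a Coleman primitive of $F_1\omega$.
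\end{proposition}

\begin{proof}
Non-torsion points are dense in $E(L')$ and have multiples close to $0$, which gives uniqueness. Let $h$ be a primitive of $F_1\omega$. By \eqref{eq:F1}, the function $h(Nz)-N^2h(z)-\log_p\psi_N(z)$ is a constant $c_N$, and we choose $h$ so that $c_2=0$. The identity $\psi_{MN}(z)=\psi_M(Nz)\psi_N(z)^{M^2}$ gives $c_2+4c_N=c_{2N}=c_N+N^2c_2$. Hence $c_N=0$ for all $N$. Near the origin, apply Lemma \ref{lem:const} first to $F_1-(\theta'/\theta)(\lambda)$ with $a=1$, and then to $h-\log_p(\theta(\lambda))$ with $a=2$.
\end{proof}

The function $\log_p\theta$ of \cite{BFK} has these properties, since their translated theta functions satisfy $\theta_{Nz_0}(Nz)=\psi_N(z+z_0)\theta_{z_0}(z)^{N^2}$.

\subsection{Algebraic independence}

\begin{proposition}\label{prop:indep}
At any point of $U(\overline L)$, the Taylor series of $E_{1,0}$, $E_{0,1}$ and the $E_{m,n}$ with $m,n\geq1$ are algebraically independent over $\cK_0:=\C_p(x,y)$.
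\end{proposition}

\begin{proof}
Let $\cK_k$ be the field generated over $\cK_0$ by the listed series of weight at most $k$. It is stable under $\partial$, with constants $\C_p$. By the Kolchin-Ostrowski theorem \cite{Ko}, primitives of elements of such a field are algebraically independent over it unless a nontrivial $\C_p$-linear combination of them lies in it. This settles weight one, as $\omega$ and $\eta$ are independent in cohomology.

Assume the assertion up to weight $k-1\geq1$, and let $g=\sum_{m=1}^{k-1}c_mE_{m,k-m}$ lie in $\cK_{k-1}$. A $\cK_0$-derivation of $\cK_{k-1}$ may be prescribed freely on the generators. Let $D_{a,b}$ be the partial derivative with respect to $E_{a,b}$, where either $(a,b)=(1,0)$, or $a,b\geq1$ and $a+b=k-1$. Let $D$ be given by $DE_{1,0}=0$ and $DE_{m,n}=E_{m,n-1}$ for $n\geq1$. The latter formula then holds for all $E_{0,n}$, by the definition of $F_n$. One checks on generators that these derivations commute with $\partial$, and that $D$ commutes with $D_{1,k-2}$.

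From $\partial g=-\sum c_mE_{m-1,k-m}$ we see that $D_{1,0}g$ is constant, and that $D_{a,b}g+c_{a+1}E_{1,0}$ is constant when $a,b\geq1$. Since $D_{1,0}$ and $D_{a,b}$ commute, $c_m=0$ for $m\geq2$. Now $D_{1,k-2}g$ and $Dg-c_1E_{1,k-2}$ are constant. Therefore $c_1=D_{1,k-2}Dg=DD_{1,k-2}g=0$.
\end{proof}

\section{The elliptic polylogarithm and its $p$-adic periods}

Here we put the polylogarithm of \cite{BL} into a form suited to our purpose, and show that its periods are the functions $\bE_k$. Its characterization by invariance under traces goes back to the same paper.

\subsection{The polylogarithm}

Let $B$ be the spectrum of $L$ or of the ring of $T$-integers of $F$, and regard $E$ as an elliptic curve over $B$. We use continuous \'etale cohomology. Let $C$ be $B$ or a connected open subscheme of $E$, and let $0\to V\to M\to\Lambda\to0$ be an extension of lisse $\Q_p$-sheaves on $C$, where $\Lambda$ is now any constant sheaf. We have the exact Koszul sequence
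$$
0\to\Sym^{n-2}M(1)\xrightarrow{\iota}V\otimes\Sym^{n-1}M\xrightarrow{\mu}\Sym^nM\to\Sym^n\Lambda\to0,
$$
where $\mu$ is multiplication and $\iota$ comes from the Weil pairing. Since $\omega\cup\eta=\pm1$, we may normalize $\iota$ so that its de Rham realization is
$$\iota(v)=X\otimes Yv-Y\otimes Xv .$$

\begin{definition}
We let $\Phi_n(C,M)$ be the space of isomorphism classes of pairs $(\cP,\mu)$, where $\cP$ is an extension of $\Q_p$ by $V\otimes\Sym^{n-1}M$ and $\mu:\cP\to\Sym^nM$ extends the multiplication. The \emph{degree} of the pair is the image in $\Sym^n\Lambda$ of $\mu(u)$, for any lift $u$ of $1$.
\end{definition}

This is the hypercohomology in degree zero of the complex $V\otimes\Sym^{n-1}M\to\Sym^nM$, placed in degrees $-1$ and $0$. So we have an exact sequence
\begin{multline}\label{eq:Phi}
0\to H^1(C,\Sym^{n-2}M(1))\to\Phi_n(C,M)\\
\xrightarrow{\deg}\Sym^n\Lambda\to H^2(C,\Sym^{n-2}M(1)),
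\end{multline}
in which the first map is push-out along $\iota$. The map $M\to\Lambda$ extends to a derivation $\Sym M\to\Sym M\otimes\Lambda$ which kills $V$. This induces
$$d:\Phi_n(C,M)\to\Phi_{n-1}(C,M)\otimes\Lambda .$$
A morphism $f:M'\to M$ which acts on $V$ by a scalar induces a map $f_*$ on $\Phi_n$, compatible with $d$.

The $K_z$ are the fibres of a sheaf $K$ on $E$, for which $\Lambda=\Q_p\mathbf1$. The rule $[z']\mapsto[Nz']$ gives an isomorphism $\nu_N:K\to[N]^*K$, which is $N$ on $V$ and the identity on $\Lambda$. Put $U_c=E\setminus E[c]$, where $c=1$ is allowed, and $c>1$ is used only over $L$. Let $N>1$ be invertible on $B$ and congruent to $1$ modulo $c$. We define an operator $\tr_N$ on $\Phi_n(U_c,K)$ by restricting to $[N]^{-1}U_c$, applying $\nu_{N*}$, taking the trace along $[N]$, and dividing by $N^2$. These operators commute with each other and with $d$. They act on the whole of \eqref{eq:Phi} and preserve the degree.

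\begin{lemma}\label{lem:eigen}
For the graded piece $\Sym^jV(1)$ of $\Sym^{n-2}K(1)$, the eigenvalues of $\tr_N$ on $H^i(U_c,\Sym^jV(1))$ are among $N^{j+2}$, $N^{j+1}$ and $N^j$. The last does not occur if $c=1$.
\end{lemma}

\begin{proof}
The map $N^{-2}\nu_{N*}$ acts on this piece by $N^j$. On a geometric fibre, the trace acts by $N^2$ on $H^0$, by $N$ on $H^1(E)$, and trivially on the residues along $E[c]$. These residues vanish if $c=1$. Now use the Leray spectral sequence.
\end{proof}

Hence $\tr_N-1$ is invertible on $H^i(U,\Sym^{n-2}K(1))$, and \eqref{eq:Phi} shows that there is a unique element
$$\pol_n\in\Phi_n(U,K)$$
of degree $\mathbf1^n/n!$ fixed by $\tr_N$. By uniqueness, it is independent of $N$ and compatible with change of base, and $d\,\pol_n=\pol_{n-1}\otimes\mathbf1$.

\subsection{The period map}\label{ss:period}

Let $C$ be the spectrum of $L$, and assume that $M$ is de Rham, as Kummer extensions are. Let $(\cP,\mu)$ be a pair of degree $a$. Since $\Fil^0$ of $\Sym^{n-2}M(1)_\dR$ is zero, multiplication is injective on $\Fil^0(V\otimes\Sym^{n-1}M)_\dR$. It also kills the extension class of $\cP$. Thus $\cP$ is de Rham by (D), and $\mu$ is a morphism of mixed representations.

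Let $\tau_\can:\Lambda\to M_\dR$ be the canonical lift. As $\Fil^0V_\dR=\C_pY$, there is a unique section $\tau:\Lambda\to\Fil^0M_\dR$ congruent to $\tau_\can$ modulo $X$. Extend both maps multiplicatively to $\Sym\Lambda$, and write $\tau(a)-\tau_\can(a)=Xw$.

The canonical lift $u_\can\in\cP_\dR$ of $1$ satisfies $\mu(u_\can)=\tau_\can(a)$, by (A). By strictness of the Hodge filtration and the injectivity above, $1$ has a unique lift $u_{\Fil}\in\Fil^0\cP_\dR$ with $\mu(u_{\Fil})=\tau(a)$. We may therefore define $\rho(\cP)\in\Sym^{n-2}M_\dR$ by
\begin{equation}\label{eq:rho}
\iota(\rho(\cP))=u_{\Fil}-u_\can-X\otimes w .
\end{equation}
Let $\rho_n(\cP)\in\Sym^{n-2}V_\dR$ be its image under the projection $M_\dR\to V_\dR$ which kills $\tau(\Lambda)$.

Each term in \eqref{eq:rho} is functorial. It follows that $\rho$ is linear, commutes with $d$, and equals $\Log$ on $H^1(L,\Sym^{n-2}M(1))$. It also follows that
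\begin{equation}\label{eq:nat}
\rho_n(f_*\xi)=N^n\rho_n(\xi)
\end{equation}
if $f:M'\to M$ acts on $V$ by $N$.

\subsection{The periods of the polylogarithm}

\begin{theorem}\label{thm:period}
For $k\geq2$ and $z\in U(L)$, we have $\rho_k(z^*\pol_k)=\bE_k(z)$.
\end{theorem}

\begin{proof}
Write $G_k(z)=\sum_{m+l=k}G_{m,l}(z)X^{m-1}Y^{l-1}$ for the left hand side, and put $G_1=0$. Invariance under $\tr_N$ and \eqref{eq:nat} show that $G_{m,l}$ satisfies \eqref{eq:dist}. Fix $n\geq2$, let $(\cP,\mu)$ represent $\pol_n$, and write $\tau=\tau(\mathbf1)$ and $\tau^{[j]}=\tau^j/j!$. Since $\rho$ commutes with $d$,
\begin{equation}\label{eq:expand}
\rho(\cP_z)=\sum_{k=2}^nG_k(z)\tau^{[n-k]}.
\end{equation}

\emph{The connections.} Let $\cW$ be $\cP$ or $\Sym^jK$. It is geometrically unipotent on $U$, so $\cW_z=\Pi(b,z)\otimes_{\Pi(b,b)}\cW_b$. The first homology of $U$ is $V$, so the weight filtration of $\Pi(b,z)$ is the filtration by powers of the augmentation ideal. Hence $\Pi(b,z)\otimes\cW_b\to\cW_z$ is a surjection of mixed representations.

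By (A) and (B), the spaces $(\cW_z)_\dR$ are thus the fibres of a unipotent connection $\cW_\dR$, and the canonical lifts are transported by $\gamma_{b,z}$. So $u_\can$ and $\tau_\can$ are horizontal sections whose coordinates are Coleman functions. The Hodge filtration of $\cW_\dR$ is the image of that of $\Pi^\dR(b,-)\otimes(\cW_b)_\dR$. The filtration of $\Pi^\dR(b,-)$ satisfies Griffiths transversality, and it extends to the canonical logarithmic extension over $E$, with $\Fil^0$ mapping onto $\cO_E$ (see \cite{H}). Therefore $\cP_\dR$ satisfies Griffiths transversality, and near $0$ its canonical extension has a section in $\Fil^0$ lifting $1$.

\emph{The section $\tau$.} The sheaf $K$ is the quotient of length one of $\Pi(0,-)$ for the curve $E$. So $K_\dR$ is a filtered connection on all of $E$, with extension class $X\otimes[\omega]+Y\otimes[\eta]$. This fixes the sign in the identification of $V_\dR$.

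An algebraic lift $\tau_\alg\in\Fil^0K_\dR$ of $\mathbf1$ over $U$ is unique up to $\cO(U)Y$. The coefficient of $X$ in $\nabla\tau_\alg$ is independent of the local choice of a lift. It is therefore regular at $0$ as well, and equals $\omega$. We may then arrange that $\nabla\tau_\alg=X\omega+Y\eta$.

Now $\tau=\tau_\alg+hY$ for a Coleman function $h$, and $\tau$ is horizontal modulo $X$. Hence $dh=-\eta$. After changing $\tau_\alg$ by a constant multiple of $Y$, we have
$$\tau=\tau_\alg+F_1Y,\qquad\nabla\tau=X\omega .$$
The formal section $\tau_0=\tau_\alg+\zeta(z)Y$ at the origin is regular, since $\nabla\tau_0=(X+s_2Y)\omega$ is regular.

\emph{The differential equation.} Consider the quotient of $\cP_\dR$ by the subconnection $Y\otimes\Sym^{n-1}K_\dR$. All lifts of $1$ to $\Fil^0\cP_\dR$ have the same image $q$ in this quotient. Thus $q$ is an algebraic section over $U$ which extends to the canonical extension. Consequently
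$$\nabla q=(X\otimes\beta)\,\omega,$$
where $\beta$ is an algebraic section of $\Sym^{n-1}K_\dR$ with at most a simple pole at $0$. By Griffiths transversality $\beta$ lies in $\Fil^0$, so that $\beta=\sum_{j=0}^{n-1}g_jY^j\tau^{[n-1-j]}$ for certain functions $g_j$.

In the quotient, \eqref{eq:rho} reads
$$X\otimes Y\rho(\cP_z)=q-u_\can-X\otimes w,\qquad Xw=\tau^{[n]}-\tau_\can^{[n]} .$$
This shows that the $G_{m,l}$ are Coleman functions. Since $\nabla w=\tau^{[n-1]}\omega$, applying $\nabla$ and using \eqref{eq:expand} gives $g_0=1$ and $\partial G_k+XG_{k-1}=g_{k-1}Y^{k-2}$ for $2\le k\leq n$. In other words,
\begin{equation}\label{eq:DE}
\partial G_{1,l}=g_l,\qquad\partial G_{m,l}=-G_{m-1,l}\quad(m\geq2).
\end{equation}

\emph{The functions $g_j$.} Put $\beta^*=\sum_jF_j(-Y)^j\tau^{[n-1-j]}$. This is the part of degree $n-1$ of
$$-Y\,\Xi(z,-Y)\,e^{\tau_\alg}=-Y\frac{\sigma(z-Y)}{\sigma(z)\sigma(-Y)}\,e^{\tau_0}.$$
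The left side shows that $\beta^*$ is algebraic on $U$. The right side shows that it has at most a simple pole at $0$.

Suppose that $j$ is minimal with $\delta:=g_j-(-1)^jF_j\neq0$; note that $j\geq1$. The first nonzero coefficient of $\beta-\beta^*$ is still $\delta$ if we expand in $\tau_\alg$ or $\tau_0$ in place of $\tau$. So $\delta$ is regular on $U$ with at most a simple pole at $0$, and hence is constant. By \eqref{eq:dist} and \eqref{eq:DE}, we have $\sum_{Nz'=z}\delta(z')=N^{2-j}\delta(z)$. This forces $\delta=0$, a contradiction.

Thus $g_l=-E_{0,l}$. By induction on $m$, the difference $G_{m,l}-E_{m,l}$ is a constant satisfying \eqref{eq:dist}, and so it vanishes.
\end{proof}

\begin{proposition}\label{prop:col}
Suppose that $E$ has good reduction. For $m,n\geq1$, the function $E_{m,n}$ agrees with the function $E^{\mathrm{col}}_{m,n}$ obtained by carrying out \S\ref{ss:E} with Coleman's original integration. In the situation of \cite{BFK}, the latter is the function defined there.
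\end{proposition}

\begin{proof}
Let $]0[$ be the residue disc of the origin. For base points outside $]0[$, Olsson's crystalline comparison theorem \cite{O} gives isomorphisms of path spaces as in (B), under which the canonical path is the Frobenius invariant path. This path computes Coleman's integrals \cite{Bes}. The definition of $G_k$ does not involve path spaces, and the complement of $]0[$ is stable under division by $N$. So the proof of Theorem \ref{thm:period}, run with these isomorphisms, shows that $G_{m,n}=E^{\mathrm{col}}_{m,n}$ outside $]0[$. Hence $E_{m,n}=E^{\mathrm{col}}_{m,n}$ there, and by differentiation the two versions of $F_1$ agree there.

On $]0[$ we treat first $F_1=E_{0,1}$, which determines all $E_{0,n}$, and then use induction on $m$. At each step the difference $\delta$ is locally constant. For $N$ prime to $p$, the relation \eqref{eq:dist} gives $\delta(Nz)=N^{m+n-2}\delta(z)$, so Lemma \ref{lem:const} applies unless $m=n=1$. In that case \eqref{eq:F1} shows that $\delta(Nz)-N^2\delta(z)$ is constant on $E\setminus E[N]$, hence zero, and the lemma applies with $a=2$.

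Finally, the functions of \cite{BFK} satisfy the conditions of Proposition \ref{prop:E} in Coleman's theory, and their $F_1^{\mathrm{col}}$ is the unique primitive of $-\eta$ satisfying \eqref{eq:dist}.
\end{proof}

\section{$p$-adic Kronecker limit formulas}

We now prove Theorems \ref{thm:main} and \ref{thm:global}. The formula of weight two comes first, since it starts the induction for the others.

\subsection{The second limit formula}

\begin{proof}[Proof of Theorem \ref{thm:main} (1)]
By Proposition \ref{prop:theta}, $\log_p\theta=-E_{1,1}+\kappa$ for a constant $\kappa$. So \eqref{eq:dist} gives $\sum_{2z'=z}\log_p\theta(z')=\log_p\theta(z)+3\kappa$. Summing \eqref{eq:logtheta} for $N=2$ over these four points, and using $\psi_2=-y$, we obtain
$$12\kappa+\log_p\prod_{2z'=z}y(z')=0 .$$
Translation by the point $(e_i,0)$ of order two multiplies $y$ by $-(e_i-e_j)(e_i-e_l)/(x-e_i)^2$, where $\{i,j,l\}=\{1,2,3\}$. The product is therefore $16\prod_{i<j}(e_i-e_j)^2=\Delta$, and $\kappa=-\frac1{12}\log_p\Delta$.
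\end{proof}

The function ${}_c\theta$ is a constant multiple of $1/\psi_c$. Hence the two sides of
\begin{equation}\label{eq:ctheta}
\log_p{}_c\theta(z)=E_{1,1}(cz)-c^2E_{1,1}(z)
\end{equation}
differ by a constant. Both are fixed by the trace along $[2]$, so \eqref{eq:ctheta} holds.

\subsection{The limit formulas of higher weight}

\begin{proof}[Proof of Theorem \ref{thm:main} (2)]
We may assume that $E[c]\subset E(L)$. Fix $N>1$ congruent to $1$ modulo $c$. Reading the sum in \eqref{eq:Theta} as the trace along $[p^r]$, we obtain classes
$$\Theta_k\in H^1(U_c,\Sym^{k-2}K(1))\subset\Phi_k(U_c,K)$$
with fibres $\Theta_k(z)$. The norm relation for ${}_c\theta$ shows that the terms are compatible as $r$ varies. It also gives
$$\sum_{Np^rz''=z}{}_c\theta(z'')\otimes[Nz'']^{k-2}=\sum_{p^rz'=z}{}_c\theta(z')\otimes[z']^{k-2},$$
which says that $\tr_N\Theta_k=\Theta_k$. For $k\geq3$ we have $d\Theta_k=\Theta_{k-1}\otimes\mathbf1$.

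Consider also the class
$$\Theta'_k:=c^2\bigl(\nu_{c*}^{-1}[c]^*\pol_k-\pol_k\bigr)\in\Phi_k(U_c,K).$$
It has degree zero and satisfies the same relation with $d$. It is fixed by $\tr_N$, since pull-back by $[c]$ commutes with the trace along $[N]$ when $c$ and $N$ are coprime. By Theorem \ref{thm:period} and \eqref{eq:nat},
$$\rho_k(z^*\Theta'_k)=c^{2-k}\bE_k(cz)-c^2\bE_k(z).$$
Expanding as in \eqref{eq:expand}, we see that $\Log(z^*\Theta'_k)$ is the right hand side of the asserted formula. It remains to show that $\delta_k:=\Theta_k-\Theta'_k$ vanishes.

Let $k=2$. The residue map sends $H^1(U_c,\Q_p(1))$ to the space of $\Q_p$-divisors of degree zero on $E[c]$. Its kernel is $H^1(E,\Q_p(1))$, where the eigenvalues of $\tr_N$ are among $N^2$ and $N$. The Kummer classes of units on $U_c$ span a $\tr_N$-stable subspace which maps onto that space of divisors. So the quotient by this subspace has no invariants, and $\delta_2$ is the Kummer class of some $\sum a_i\otimes f_i\in\Q_p\otimes\cO(U_c)^\times$.

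By \eqref{eq:ctheta}, we have $\sum a_i\log_pf_i(z)=\Log(z^*\delta_2)=0$ for all $z$. Differentiating and taking residues gives $\sum a_i\operatorname{div}f_i=0$. Thus $\delta_2$ is an invariant element of $H^1(E,\Q_p(1))$, and it is zero.

Let $k\geq3$. By induction $d\delta_k=0$, so $\delta_k$ lies in the image of $H^1(U_c,\Sym^{k-2}V(1))$. By Lemma \ref{lem:eigen}, the operator $\tr_N$ has no eigenvalue $1$ there. Hence $\delta_k=0$.
\end{proof}

\subsection{The global formula}

\begin{proof}[Proof of Theorem \ref{thm:global}]
Let $B$ be the spectrum of the $T$-integers and $\Lambda=E(F)\otimes\Q_p$. Let $M$ be the extension of $\Lambda$ by $V$ whose class is the Kummer map $\Lambda\to H^1(G_T,V)$, and put $\Phi_k=\Phi_k(B,M)$. By \eqref{eq:Phi} this space is finite-dimensional, and $\Phi_1=\Lambda$.

A point $z\in\Sigma_T$ is a section of $U$ over $B$. There is a unique morphism $K_z\to M$ which is the identity on $V$ and induces $\mathbf1\mapsto z$. We let $\{z\}_k$ be the image of $z^*\pol_k$. Then $d\{z\}_k=\{z\}_{k-1}\otimes z$.

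The derivation is injective on $\Sym^k\Lambda$, so any element of $\ker d$ has degree zero. Consider the exact sequence
$$0\to\Sym^{k-2}V(1)\to\Sym^{k-2}M(1)\to\Sym^{k-3}M(1)\otimes\Lambda .$$
By the Frobenius weights at a prime outside $T$, no subquotient of its terms has $G_T$-invariants. So it remains exact after applying $H^1(G_T,-)$, which proves (1). For (2), we restrict to $L$ and use the map $\rho_k$ of \S\ref{ss:period}. The assertion follows from \eqref{eq:nat} and Theorem \ref{thm:period}.
\end{proof}

\section{Eisenstein-Kronecker functions at integral points}

This last section bounds the global cohomology groups of Theorem \ref{thm:global}. We follow the Iwasawa-theoretic strategy of Kim \cite{Km2} and of Coates and Kim \cite{CK}. They use complex multiplication to count the zeros of a power series in commuting variables. The following lemma replaces that step.

\subsection{Measures acting on symmetric powers}

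\begin{lemma}\label{lem:corank}
Let $G$ be a closed subgroup of $1+p^2M_2(\Z_p)$, and let $f\in\Z_p[[G]]$ be nonzero. Let $c_j$ be the dimension of the cokernel of $f$ on $\Sym^j\Q_p^2$. Then $\sum_{j\leq N}c_j=O(N)$.
\end{lemma}

The count of monomials below is adapted from the work of Fu \cite{Fu} on $\mathrm{SL}_2$. The non-vanishing statement is of the kind proved by Ardakov and Wadsley \cite{AW}.

\begin{proof}
Regard $\Sym^j\Q_p^2$ as the space of forms of degree $j$ in $x_1,x_2$, and write $gx_i=g_{i1}x_1+g_{i2}x_2$. Let $\mathcal D$ be the $p$-adically complete ring of differential operators
$$\sum_{|\alpha|=|\beta|}a_{\alpha\beta}\,x^\alpha\partial_x^\beta,\qquad a_{\alpha\beta}\in\Z_p,\quad a_{\alpha\beta}\to0 .$$
By Taylor's formula, $g\in G$ acts as the element $\sum_\beta(gx-x)^\beta\partial_x^\beta/\beta!$ of $\mathcal D$. The convergence is uniform in $g$, as $p^{2|\beta|}/\beta!\to0$. Viewing $f$ as a measure and integrating, we find that it acts as an element $\mathbf f\in\mathcal D$.

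We claim that $\mathbf f\neq0$. We may assume that $p$ does not divide $f$. Then the Amice transform
$$\mathcal A(t,u)=\int_G\ \prod_{i=1}^2(1+t_i)^{g_{i1}}(1+u_i)^{g_{i2}}\,df(g)\in\Z_p[[t_1,t_2,u_1,u_2]]$$
has nonzero reduction $\overline{\mathcal A}$ modulo $p$. Suppose that $\mathbf f=0$, and let $q$ be a power of $p$. Evaluating at $(x_1,x_2)=(1,q)$ gives
$$\int_G P(g_{11}+qg_{12},\,g_{21}+qg_{22})\,df(g)=0$$
for every polynomial $P$ over $\Q_p$. Taking products of binomial coefficients for $P$, we see that $\mathcal A$ vanishes under $u_i=(1+t_i)^q-1$. Hence $\overline{\mathcal A}(t_1,t_2,t_1^q,t_2^q)=0$.

Choose a monomial $t^au^b$ occurring in $\overline{\mathcal A}$ with $|b|$ minimal, and take $q>|a|$. If $t^{a'}u^{b'}$ also occurs and $a'+qb'=a+qb$, then $b'\leq b$ in each coordinate, so $(a',b')=(a,b)$. Thus $t^{a+qb}$ survives the substitution. This contradiction proves the claim.

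Divide $\mathbf f$ by a power of $p$ so that its image in $\mathcal D/p\mathcal D$ is nonzero. The monomials $x^\alpha\partial_x^\beta$ form a basis of this quotient. Order them by $|\beta|$ and then lexicographically; leading exponents then add under multiplication. Let $(\alpha_0,\beta_0)$ be the leading exponent of $\mathbf f$ modulo $p$. Let $\mathcal R$ be the $\Z_p$-span of those monomials whose exponent is not coordinatewise at least $(\alpha_0,\beta_0)$. Division with remainder gives
$$\mathcal D=\mathbf f\mathcal D+\mathcal R+p\mathcal D .$$

Let $\mathcal D_N$ be the image of $\mathcal D$ in $\mathcal M_N:=\prod_{j\leq N}\End(\Sym^j\Q_p^2)$. The monomials with $|\beta|=j$ kill the forms of degree less than $j$, and act in degree $j$ as nonzero multiples of the matrix units. So $\mathcal D_N$ is a finitely generated $\Z_p$-module which spans $\mathcal M_N$. By Nakayama's lemma, $\mathcal M_N/f\mathcal M_N$ is spanned by the monomials of $\mathcal R$ with $|\beta|\leq N$.

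For $j\geq|\beta_0|$, the number of such monomials with $|\beta|=j$ is $(j+1)^2-(j+1-|\beta_0|)^2=O(j)$. Therefore
$$\sum_{j\leq N}(j+1)c_j=\dim\mathcal M_N/f\mathcal M_N=O(N^2).$$
This gives $\sum_{N/2<j\leq N}c_j=O(N)$, and summing over dyadic intervals proves the lemma.
\end{proof}

\subsection{Proof of the finiteness theorem}

Let $E$ be defined over $\Q$, and put $h^i(j)=\dim H^i(G_T,\Sym^jV(1))$. Implied constants may depend on $E$, $p$ and $T$.

\begin{proposition}\label{prop:h}
We have $\sum_{j\leq N}h^2(j)=O(N)$ and $\sum_{j\leq N}h^1(j)=N^2/4+O(N)$.
\end{proposition}

\begin{proof}
Let $F'=\Q(E[p^2])$, $F_\infty=\Q(E[p^\infty])$ and $G=\mathrm{Gal}(F_\infty/F')$. Then $G$ is a closed subgroup of $1+p^2M_2(\Z_p)$, and $R=\Z_p[[G]]$ is a noetherian domain. Let $G'_T$ and $G_{T,\infty}$ be the subgroups of $G_T$ fixing $F'$ and $F_\infty$. Consider the Iwasawa cohomology
$$\mathcal H=H^2(G'_T,R(1)),$$
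which is a finitely generated right $R$-module.

The module $\mathcal H$ is torsion. Indeed, $F_\infty$ is a union of fields $F''(\mu_{p^\infty})$ with $F''$ a number field. So $H^2(G_{T,\infty},\mu_{p^\infty})=0$ by the weak Leopoldt theorem for cyclotomic extensions (\cite{NSW} \S10.3). Jannsen's spectral sequence \cite{J}
$$\operatorname{Ext}^a_R\bigl(H^b(G_{T,\infty},\mu_{p^\infty})^\vee,R\bigr)\Rightarrow H^{a+b}(G'_T,R(1))$$
then shows that only terms with $a>0$ contribute to $\mathcal H$, and these are torsion.

Thus $\mathcal H$ is a quotient of a finite sum $\bigoplus_iR/f_iR$ with $f_i\neq0$. Since $F'$ is totally imaginary, $G'_T$ has $p$-cohomological dimension at most two. By right exactness, $H^2(G'_T,W(1))=\mathcal H\otimes_RW$ for each finitely generated left $R$-module $W$. Restriction to $G'_T$ is injective with rational coefficients, so
$$h^2(j)\leq\sum_i\dim\bigl(\Sym^jV/f_i\Sym^jV\bigr).$$
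Lemma \ref{lem:corank} gives the first estimate.

We have $h^0(j)=0$. By Tate's Euler characteristic formula, $h^1(j)-h^2(j)$ is the dimension of the minus eigenspace of complex conjugation on $\Sym^jV(1)$. This is $j/2+O(1)$, which gives the second estimate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
A nonempty fibre of $\Sel_k\to\Sel_{k-1}$ is an affine space of dimension $h^1(k-2)$. So Proposition \ref{prop:h} gives
$$\dim\Sel_N\leq\dim\Lambda+\sum_{j\leq N-2}h^1(j)=N^2/4+O(N).$$
The target of $(\rho_k)_{2\leq k\leq N}$ has dimension $N(N-1)/2$. Hence for large $N$ there is a nonzero polynomial $P$ vanishing on the image of $\Sel_N(\C_p)$. The locally analytic function $P(\bE_2(z),\dots,\bE_N(z))$ on $U(\Q_p)$ vanishes on $Z_N$. By Proposition \ref{prop:indep} its Taylor series at each point is nonzero. So it has only finitely many zeros in any compact subset.

For the last assertion, enlarge $T$ to contain $S$. Consider the maximal metabelian quotient of class $N$ of the unipotent fundamental group of $U$. Its graded pieces are $V$ and the $\Sym^jV(1)$ for $0\leq j\leq N-2$ (see \cite{BBD} \S2). Its global Selmer variety has dimension at most
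$$\dim H^1(G_T,V)+\sum_{j\leq N-2}h^1(j)=N^2/4+O(N).$$
Its local Selmer variety at $p$ has dimension $1+N(N-1)/2$, which is larger for large $N$. Since the unipotent Albanese map has Zariski dense image on each residue disc, this inequality implies the finiteness of $U(\Z_p)_{S,N}$, by Kim's criterion \cite{Km1}.
\end{proof}

\end{document}
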